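# Deterministic Polylogarithmic Time Separates Concurrent from Exclusive Reading

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a total Boolean function of $n$ variables that a CREW PRAM computes in $O(\log\log n)$ steps with $o(n)$ processors, but on which every EREW PRAM needs $\Omega(\log n)$ steps. Whether the two models can be separated on a complete Boolean domain was left open by Gafni, Naor and Ragde (1989) and by Fich and Wigderson (1990). The gap is the largest possible. The lower bound holds for any number of processors and any word size, for randomized machines, and even when concurrent writing is allowed. The function is a query of index logic, the logic that captures deterministic polylogarithmic time. We also determine its complexity for every bound on the number of simultaneous readers of a cell.

## 1. Introduction

Parallel random-access machines (PRAMs) are classified by whether several processors may read, or write, one memory cell in the same step. This gives the familiar chain of EREW, CREW and CRCW machines, where E stands for exclusive and C for concurrent. The power of concurrent writing is well understood. The OR of $n$ bits takes constant time on a CRCW PRAM and $\Omega(\log n)$ steps on a CREW PRAM [3]. Moreover, the CREW time of a Boolean function is, up to a constant factor, the logarithm of its decision tree depth [12].

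Much less is known about concurrent reading. It is known to help for problems with many outputs, with a promise on the input, or with inputs from a very large range. To our knowledge, the following basic question has remained open [1, 6, 8]:

> Is there a family of total Boolean functions $\{0,1\}^n\to\{0,1\}$ that CREW PRAMs compute asymptotically faster than EREW PRAMs?

We answer it affirmatively, with a function of CREW time $O(\log\log n)$ and EREW time $\Omega(\log n)$. Neither bound can be improved for a function that depends on $\Omega(n)$ of its variables.

The function is definable in the *index logic* of Ferrarotti, González, Turull Torres, Van den Bussche and Virtema [5], which captures deterministic polylogarithmic time. Their idea is to keep the elements of the input apart from the logarithmically many bit positions that address them. A formula reaches an element by defining the bits of its address, and a fixed point on the bit positions lets each address depend on what has been read before.

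Our function walks down a binary tree of logarithmic height. The bit that tells us where to go from a node is stored in a table, at an address defined from the node and from a short key. The key is part of the input. With concurrent reading, all nodes learn the key at once, fetch their bits, and shortcut the walk. With exclusive reading, the key spreads slowly. The difficulty is to show that the unboundedly many processors that have not seen the key cannot prepare anything useful for those that have.

For this purpose we introduce *sorting processes*, a simple model that simulates exclusive reading together with concurrent writing. We compare the run of such a process with a reference run in which the key is set to zero. A second moment estimate shows that each piece of information in the reference run concerns essentially one node of the tree. It follows that the difference between the two runs travels down the tree at bounded speed.

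The proof also gives a tight trade-off between time and the number of simultaneous readers, and an optimal lower bound for evaluating Boolean decision trees.

**Related work.** The closest earlier results are the following.

1. Snir [14] proved that searching a sorted table of $n$ numbers takes $\Theta(\sqrt{\log n})$ steps on an EREW PRAM with unboundedly many processors, against $O(1)$ on a CREW PRAM. The problem has a promise, and the proof uses Ramsey's theorem on a very large range of numbers.
2. Gafni, Naor and Ragde [8] removed the promise, but not the large range.
3. Fich and Wigderson [6] studied the evaluation of Boolean decision trees, which has CREW time $O(\log\log n)$. They proved an $\Omega(\sqrt{\log n})$ bound for exclusive-read machines in which each cell can be written only by a fixed owner (EROW PRAMs). This restriction removes the ability of an EREW PRAM to choose where to write, and so to convey information by not writing.
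4. Beame, Fich and Sinha [1] proved an $\Omega(\ell/(c+\log^*\ell))$ bound for trees of height $\ell$, on EREW PRAMs that communicate through only $c$ shared cells.

Our bound needs none of these restrictions. It improves on the bound in item 3 even for EROW PRAMs.

Several ingredients have earlier sources. Using a decision tree as the hard problem goes back to [6, 8], and the tension between spreading a key and searching with it goes back to [14]. The slow spread of a single bit under exclusive reading is analysed in [2]. Our address function is the convolution hash family of [11]. Lemma 1 is an elementary relative of the theorem of Friedgut, Kalai and Naor [7], and moments of sensitivity are related to random restrictions in [9]. Owner writing is due to Dymond and Ruzzo [4]. Machines with exclusive reading and concurrent writing are studied in [10].

## 2. Preliminaries

Logarithms are binary, and $\triangle$ denotes symmetric difference. Random bit strings are uniform. We write $x^i$ for the string $x$ with bit $i$ flipped.

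A Boolean function $g$ is *sensitive to $i$ at $x$* if $g(x)\ne g(x^i)$. The number of such $i$ is denoted $s(g,x)$. If $S$ maps strings to subsets of a finite set $\Omega$, we put
$$
s_\omega(x)=\bigl|\{i:\omega\in S(x)\triangle S(x^i)\}\bigr|,\qquad
\Lambda(S)=\mathbb E_x\sum_{\omega\in\Omega}s_\omega(x)^2 .
$$

Let $z'$ arise from a random string $z$ by redrawing the coordinates in a set $J$. Redrawing them one at a time shows that every function $\varphi$ satisfies
$$
\Pr[\varphi(z)\ne\varphi(z')]\le\tfrac12\sum_{j\in J}\Pr[\varphi(z)\ne\varphi(z^j)].\tag{1}
$$

**Lemma 1.** *Let $g$ be a Boolean function, and let $\beta=\mathbb E_z[s(g,z)(s(g,z)-1)]$. Some Boolean function of at most one coordinate differs from $g$ on at most a fraction $3\beta/2$ of the inputs.*

*Proof.* Let $A_i$ be the set of inputs at which $g$ is sensitive to $i$. It is closed under flipping $i$. Put $\alpha_i=\Pr[A_i]$ and $\beta_{ij}=\Pr[A_i\cap A_j]$, so that $\beta=\sum_i\sum_{j\ne i}\beta_{ij}$.

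If $z\in A_i$ and $z^j\notin A_i$, then $z$ or $z^i$ lies in $A_i\cap A_j$. Hence flipping $j\neq i$ changes membership in $A_i$ with probability at most $4\beta_{ij}$. Applying (1) to the indicator of $A_i$, with all coordinates redrawn, gives
$$
\alpha_i(1-\alpha_i)\le\sum_{j\ne i}\beta_{ij}.
$$

Choose $\nu$ with $\alpha_\nu$ maximal, and let $i\ne\nu$. If $\alpha_i\le2/3$, we obtain $\alpha_i\le3\sum_{j\ne i}\beta_{ij}$. Otherwise $\beta_{i\nu}\ge1/3$, and the same inequality holds. Thus $\sum_{i\ne\nu}\alpha_i\le3\beta$.

By (1), redrawing all coordinates except $\nu$ changes $g$ with probability at most $3\beta/2$. Some fixed choice of the redrawn values does at least as well, and it defines the required function. ∎

## 3. Parallel random-access machines

We use the standard model for lower bounds [3, 12]. A PRAM for inputs of length $n$ has an arbitrary finite number of shared cells and of processors, the latter numbered $1,2,\dots$. The first $n$ cells initially hold one input bit each. All other initial contents and states are fixed. Cell size and local computation are unrestricted.

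A step has two phases. In the *read phase*, each processor reads at most one cell, chosen according to its state, and changes state. In the *write phase*, each processor writes to at most one cell, with the cell and the value determined by its state. If several processors write to one cell, the one with the least number succeeds. A designated cell holds the output at the end.

A machine has *contention $\kappa$* if, on every input, at most $\kappa$ processors read any one cell in any step. We distinguish the following machines.

- An **ERCW** PRAM has contention $1$.
- A **CREW** PRAM never has two simultaneous writers to a cell.
- An **EREW** PRAM satisfies both conditions.
- A **CROW** PRAM is a CREW PRAM in which each cell can be written by only one fixed processor.

A randomized machine is a probability distribution over deterministic machines of the same kind.

Every Boolean function has EREW time $O(\log n)$, since a binary tree of processors can collect the whole input. In the other direction we have the following theorem of Simon, which we use only to show that our bounds are tight.

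**Fact 1** ([13]). *A Boolean function that depends on $N$ variables requires $\Omega(\log\log N)$ steps on a CREW PRAM.*

## 4. Sorting processes

In this section we replace PRAMs by a model with a single operation, which passes from an ordered set to the set of its consecutive pairs.

Let $\Omega$ be a finite set with a linear order $\prec$, extended by two end markers $-\infty$ and $+\infty$. An *interval* of $\Omega$ is a pair $(p,q)$ with $p\prec q$, where end markers are allowed. An element $r$ is *inside* this interval if $p\prec r\prec q$. For $S\subseteq\Omega$, let $\operatorname{Adj}(S)$ be the set of intervals formed by consecutive members of $S\cup\{-\infty,+\infty\}$.

**Definition 1.** A *sorting process* with $T\ge1$ rounds, for inputs of length $n$, consists of finite linearly ordered sets $\Omega_0,\dots,\Omega_T$ and sets $O\subseteq Q\subseteq\Omega_T$, as follows.

- $\Omega_0$ is the disjoint union of $\{1,\dots,n\}\times\{0,1\}$ and a set $U$.
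- $\Omega_{t+1}$ is a set of intervals of $\Omega_t$, with an arbitrary order of its own.

The *run* on input $w$ is given by
$$
S_0(w)=U\cup\{(i,w_i):1\le i\le n\},\qquad
S_{t+1}(w)=\operatorname{Adj}(S_t(w))\cap\Omega_{t+1}.
$$
We require $|S_T(w)\cap Q|=1$ for all $w$. The *output* is the bit $|S_T(w)\cap O|$.

**Theorem 1.** *A PRAM with contention $\kappa$ that runs for $\tau\geq 1$ steps can be simulated by a sorting process with $2\tau(1+\lceil\log\kappa\rceil)$ rounds.*

*Proof.* Call the processors and cells *agents*. The set $S_t(w)$ will contain exactly one element for each agent, called its *view*. A view determines the agent and its current state or contents. Initially the view of input cell $i$ is $(i,w_i)$, and the other agents form $U$. For $t>0$, we let $\Omega_t$ consist of all views that occur after round $t$ on some input.

Suppose first that $\kappa=1$. To simulate a read phase, label each view of a cell $C$ by $(C,0)$, and label each view of a processor $P$ about to read $C$ by $(C,P)$. Order the views lexicographically by label. Put unlabelled views last, and break ties arbitrarily. The new view of an agent is the interval of $\operatorname{Adj}(S_t(w))$ whose right end is its old view. For a reader, the left end is the view of the cell it reads. So the new view determines the new state. The one unused interval ends in $+\infty$ and does not belong to $\Omega_{t+1}$.

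For a write phase, use the same labels with writing in place of reading. The new view of an agent is now the interval whose left end is its old view. If a cell has any writers, the right end is the view of the least of them. Otherwise the right end is not the view of a writer to this cell. In both cases the new view determines the new contents. The unused interval begins with $-\infty$ and is again discarded.

For general $\kappa$, give each processor an additional private cell. The read round above arranges the readers of each cell in a list. The first reader learns the contents, and every other reader obtains a pointer to its predecessor. Now repeat the following two phases $\lceil\log\kappa\rceil$ times:

- Each reader writes to its private cell the contents, if it knows them, and its pointer otherwise.
- Each uninformed reader copies what it finds in the private cell of the reader to which it points.

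After $j$ repetitions, the first $2^j$ readers of each list are informed, and every other reader points $2^j$ places back. All these reads are therefore exclusive, and each repetition costs two rounds.

Finally, let $Q$ be the set of final views of the output cell, and let $O$ consist of those with contents $1$. ∎

We need two properties of $\operatorname{Adj}$.

### 4.1. Comparing two modifications

The *neighbours* of $\omega\in\Omega$ in $S$ are the nearest members $p\prec\omega$ and $q\succ\omega$ of $S\cup\{-\infty,+\infty\}$. Whether or not $\omega$ belongs to $S$, we have
$$
\operatorname{Adj}(S\triangle\{\omega\})\,\triangle\,\operatorname{Adj}(S)=\{(p,q),(p,\omega),(\omega,q)\}.\tag{2}
$$
Consequently,
$$
|\operatorname{Adj}(S)\triangle\operatorname{Adj}(S')|\le3\,|S\triangle S'|.\tag{3}
$$
Write $F(B,Z)=\operatorname{Adj}(B\triangle Z)\triangle\operatorname{Adj}(B)$ for the effect of modifying $B$ by $Z$.

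**Lemma 2.** *Let $B,B',Z,Z'\subseteq\Omega$. Let $K$ be the number of elements of $Z$ whose pair of neighbours in $B$ differs from that in $B'$. Then*
$$
|F(B,Z)\triangle F(B',Z')|\le3\,|Z\triangle Z'|+6K.
$$

*Proof.* We first show, by induction on $|Y|$, that $F(B,Y)=F(B',Y)$ whenever every element of $Y$ has the same neighbours in $B$ and $B'$. This is clear for empty $Y$. For $\omega\in Y$ we have
$$
F(B,Y)=F(B,\{\omega\})\,\triangle\,F(B\triangle\{\omega\},Y\setminus\{\omega\}).
$$
By (2), the first term is the same for $B$ and $B'$. For the second term, it suffices to check that every other $\eta\in Y$ has the same neighbours in $B\triangle\{\omega\}$ and $B'\triangle\{\omega\}$.

By symmetry assume $\eta\prec\omega$, so the lower neighbour of $\eta$ does not change. Let $q$ be its common upper neighbour in $B$ and $B'$.

- If $q\prec\omega$, it does not change either.
- If $q=\omega$, it is replaced in both sets by the common upper neighbour of $\omega$.
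- If $q\succ\omega$, then $\omega$ belongs to neither set, and it becomes the upper neighbour in both.

This completes the induction.

Now let $Y$ be $Z$ without its $K$ exceptional elements. By (3),
$$
|F(B,Z)\triangle F(B,Y)|\le3K,\qquad
|F(B',Z')\triangle F(B',Y)|\le3(|Z\triangle Z'|+K).
$$
Since $F(B,Y)=F(B',Y)$, the lemma follows. ∎

### 4.2. The second moment of sensitivity

After one round, a single interval may be sensitive to every input bit, as happens when a concurrent write computes an OR. On average, however, sensitivity grows slowly.

**Lemma 3.** *Every map $S$ from $\{0,1\}^m$ to subsets of $\Omega$ satisfies $\Lambda(\operatorname{Adj}\circ S)\le27\,\Lambda(S)$.*

*Proof.* Write $\Lambda=\Lambda(S)$ and set $s_{\pm\infty}=0$. For an interval $I$, let $s_I(x)$ be its sensitivity under $\operatorname{Adj}\circ S$. We split $\mathbb E_x\sum_Is_I(x)^2$ according to whether $I$ belongs to $\operatorname{Adj}(S(x))$.

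*Absent intervals.* Fix $x$. For each $I\notin\operatorname{Adj}(S(x))$, choose a reason for its absence. This is an element $\omega\in\Omega$ in one of three roles:

- $\omega\notin S(x)$ is the left end of $I$;
- $\omega\notin S(x)$ is the right end of $I$;
- $\omega\in S(x)$ is inside $I$.

If $I\in\operatorname{Adj}(S(x^i))$, then flipping $i$ changes the membership of $\omega$. Moreover, for each $i$, at most one interval of $\operatorname{Adj}(S(x^i))$ has a given $\omega$ in a given role. So the numbers $s_I(x)$ with a given reason sum to at most $s_\omega(x)$, and their squares sum to at most $s_\omega(x)^2$. At the fixed input $x$, an element can play at most two roles. Absent intervals thus contribute at most $2\Lambda$.

*Present intervals.* For $I=(p,q)\in\operatorname{Adj}(S(x))$, let $c_I(x)$ count the $i$ for which $S(x^i)$ has an element inside $I$. Then
$$
s_I(x)\le s_p(x)+s_q(x)+c_I(x).\tag{4}
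$$
Put $C=\mathbb E_x\sum_{I\in\operatorname{Adj}(S(x))}c_I(x)^2$. We claim that $C\le9\Lambda$.

The number $2^mC$ counts the tuples $(x,I,i,j)$ such that $I\in\operatorname{Adj}(S(x))$ and both $S(x^i)$ and $S(x^j)$ have elements inside $I$. Let $r_i$ and $r_j$ be the least such elements. Neither belongs to $S(x)$, and either of them, together with $x$, determines $I$. There are three cases.

(a) *$r_i=r_j$*, which includes $i=j$. The membership of $r_i$ is sensitive to both $i$ and $j$ at $x$. These tuples contribute at most $\Lambda$ to $C$.

(b) *$r_j\prec r_i$ and $r_j\notin S((x^i)^j)$.* The membership of $r_j$ is sensitive to both $i$ and $j$ at $x^j$. Since $(x^j,r_j,i,j)$ determines the tuple, the contribution is at most $\Lambda$.

(c) *$r_j\prec r_i$ and $r_j\in S((x^i)^j)$.* Put $y=x^i$, and let $J$ be the interval of $\operatorname{Adj}(S(y))$ with right end $r_i$. By the minimality of $r_i$, the left end of $J$ is at most the left end of $I$. So $r_j$ is inside $J$. Hence $j$ is counted by $c_J(y)$, while $i$ is counted by $s_{r_i}(y)$. Since $(y,J,i,j)$ determines the tuple, the contribution is at most
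$$
\mathbb E_y\sum_{J=(p',r)\in\operatorname{Adj}(S(y))}s_r(y)\,c_J(y)\le\sqrt{\Lambda C}.
$$
Here we used the Cauchy–Schwarz inequality, and the fact that each $r$ is the right end of at most one present interval.

The case $r_i\prec r_j$ is symmetric to (b) and (c). Altogether $C\le3\Lambda+2\sqrt{\Lambda C}$, which gives $C\le9\Lambda$.

By (4) and the triangle inequality for the Euclidean norm, present intervals contribute at most $(\sqrt\Lambda+\sqrt\Lambda+3\sqrt\Lambda)^2=25\Lambda$. Adding the absent intervals gives $27\Lambda$. ∎

## 5. The indexed walk

We now define the separating function. Fix $h\ge3$, and put $m=2^{4h}$ and $n=m+9h$. Thus $h=\Theta(\log n)$.

Let $V=\{1,\dots,2^{h+1}-1\}$ be the complete binary tree of height $h$, with root $1$, in which the children of $v$ are $2v$ and $2v+1$. We write $v[j]$ for the binary digit of $v$ of weight $2^j$.

An input consists of a *table* $x=x_0\cdots x_{m-1}$ followed by a *key* $u=(a,b)$, where $a=a_0\cdots a_{5h-1}$ and $b=b_0\cdots b_{4h-1}$. The *address* $\operatorname{adr}_u(v)$ of a node $v$ is the number below $m$ whose $i$-th binary digit is
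$$
b_i\oplus\bigoplus_{j=0}^{h}a_{i+j}\,v[j]\qquad(0\le i<4h).\tag{5}
$$

**Definition 2.** Put $z_v=x_{\operatorname{adr}_u(v)}$ for $v\in V$. Define a path by $v_0=1$ and $v_{d+1}=2v_d+z_{v_d}$ for $d<h$. The *indexed walk* is the function
$$
\mathrm{IW}_h(x,u)=z_{v_h}.
$$

This function is defined on all of $\{0,1\}^n$.

For a random key and distinct nodes $v,v'$, the two addresses are independent and uniform. Indeed, let $j$ be the highest digit in which $v$ and $v'$ differ. The $i$-th digit of the bitwise XOR of the two addresses is $a_{i+j}$ plus a sum of earlier bits of $a$. So this XOR is uniform. For each fixed $a$, the first address is uniform because of $b$.

### 5.1. Expressing the walk in index logic

A random-access Turing machine evaluates $\mathrm{IW}_h$ by reading the $9h$ key bits and $h+1$ table bits, in time polynomial in $h$. Index logic captures deterministic polylogarithmic time on ordered structures [5, Theorem 2]. Hence one sentence defines the indexed walk for all $h$, when the input is given as a unary relation $P$.

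In fact, a move of the walk is a single use of the indexing quantifier. Let a relation $X$ on bit positions hold the digits of the current node, and let $\theta(X,\mathtt i)$ say that digit $\mathtt i$ in (5) is $1$. The walk turns right exactly when
$$
\exists y\,\bigl(y=\mathit{index}\{\mathtt i:\theta(X,\mathtt i)\}\wedge P(y)\bigr).
$$

### 5.2. Evaluating the walk with concurrent reading

**Theorem 2.** *A CROW PRAM with $O(n^{1/4}\log n)$ processors and words of $O(\log n)$ bits computes $\mathrm{IW}_h$ in $O(\log\log n)$ steps. For every $\kappa\ge2$, a CROW PRAM with contention $\kappa$ computes it in $O(\log n/\log\kappa+\log\log n)$ steps.*

*Proof.* Collect the key in one cell, using $O(\log h)$ steps. Assign $h+1$ processors to each node $v$, and let all of them read this cell. By (5), the address of $v$ is the bitwise XOR of $b$ and at most $h+1$ truncated shifts of $a$. The processors of $v$ compute it in $O(\log h)$ steps, and one of them reads $z_v$.

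For $v$ of depth divisible by $2^i$, let $J_i(v)$ be the node reached from $v$ after $2^i$ moves, stopping at a leaf. The value $J_0(v)$ is known from $z_v$. If $J_i(v)$ is a leaf, then $J_{i+1}(v)=J_i(v)$. Otherwise $J_{i+1}(v)=J_i(J_i(v))$. In the latter case $J_i(v)$ lies exactly $2^i$ levels below $v$, so the required reads are exclusive. After $\lceil\log h\rceil$ stages the root knows $v_h$, and it fetches $z_{v_h}$.

Concurrent reading is used only for the key, and for table bits shared by several nodes. With contention $\kappa$, distribute the key along a $\kappa$-ary tree, in $O(1+h/\log\kappa)$ steps. Each processor can then work out which nodes share its address. The least such node reads the table bit and distributes it in the same way. ∎

## 6. The lower bound

Fix a sorting process with $T$ rounds for inputs $(x,u)$. Its *reference run* on the table $x$ is
$$
B_t(x)=S_t(x,\mathbf 0),
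$$
where $\mathbf 0$ is the all-zero key. We first analyse this run, and then its difference from the actual run.

### 6.1. The reference run

The *setting* of an input $(x,u)$ consists of the key $u$ and the table bits outside $\operatorname{adr}_u(V)$. If $\operatorname{adr}_u$ is injective, the inputs with this setting correspond bijectively to the strings $z\in\{0,1\}^V$ of Definition 2. We then regard both runs as functions of $z$.

Call a setting *simple* if $\operatorname{adr}_u$ is injective and there is a set $G\subseteq\{0,1\}^V$, of density at least $1-2^{-h}$, with the following property. For every $t<T$ and every interval $I$ of $\Omega_t$, the indicator of $I\in\operatorname{Adj}(B_t(z))$ agrees on $G$ with a Boolean function of at most one coordinate.

**Lemma 4.** *The setting of a random input is simple with probability at least $1-20\cdot27^T2^{-h}$.*

*Proof.* Let $\mathcal F$ be the family of indicators of $I\in\operatorname{Adj}(B_t(x))$, indexed by $t<T$ and $I$. These are functions of the table alone. We have $\Lambda(B_0)=2m$, and discarding intervals cannot increase $\Lambda$. So Lemma 3 gives
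$$
\sum_{g\in\mathcal F}\mathbb E_x\,s(g,x)^2\le\sum_{t=1}^{T}2m\cdot27^t\le3m\cdot27^T.
$$

Let $Y(x,u)$ count the triples $(g,v,v')$ with $g\in\mathcal F$ and $v\ne v'$ such that $g$ is sensitive at $x$ to both $\operatorname{adr}_u(v)$ and $\operatorname{adr}_u(v')$. The two addresses are uniform, and they are independent of each other and of $x$. Therefore
$$
\mathbb E\,Y\le\frac{|V|^2}{m^2}\cdot3m\cdot27^T\le12\cdot27^T4^{-h}.
$$

Fix a setting with injective addresses, and apply Lemma 1 to each $g\in\mathcal F$ as a function of $z$. The resulting values of $\beta$ sum to $\mathbb E[Y\mid\text{setting}]$. Let $G$ be the set on which every $g$ agrees with its approximation. Its complement has density at most $\frac32\mathbb E[Y\mid\text{setting}]$.

By Markov's inequality, this last quantity exceeds $2^{-h}$ with probability at most $18\cdot27^T2^{-h}$. The addresses fail to be injective with probability at most $\binom{|V|}2/m\le2\cdot4^{-h}$. The lemma follows. ∎

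**Lemma 5.** *In a simple setting, the following hold for $z$ ranging over $G$.*

(a) *For each $t<T$ and $\omega\in\Omega_t$, the neighbours of $\omega$ in $B_t(z)$ depend only on a fixed set $N_t(\omega)\subseteq V$ of at most two coordinates.*

(b) *The output of the reference run depends on at most one coordinate.*

*Proof.* Consider a family of intervals of which exactly one belongs to $\operatorname{Adj}(B_t(z))$, for every $z$. On $G$, each of their indicators agrees with a constant or a literal. Two literals on different coordinates are both true on a quarter of all strings. Since $G$ has density greater than $3/4$, they would both be true somewhere on $G$, which is impossible. So all the literals use the same coordinate, and on $G$ this coordinate determines which member of the family is present.

For (a), apply this to the intervals $(p,q)$ with $p\prec\omega\preceq q$, and to those with $p\preceq\omega\prec q$. They determine the lower and the upper neighbour, respectively. For (b), apply it to the family $Q$, with $t=T-1$. ∎

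### 6.2. The difference between the runs

Fix a simple setting, with key $u$, and put
$$
Z_t(z)=S_t(x,u)\triangle B_t(x).
$$
The set $Z_0$ concerns only the key. It is independent of $z$ and has at most $18h$ elements. Moreover,
$$
Z_{t+1}(z)=F(B_t(z),Z_t(z))\cap\Omega_{t+1},\qquad |Z_t(z)|\le18h\cdot3^t,\tag{6}
$$
where the inequality follows from (3).

Let $z$ be random. For $0\le d\le h$, obtain $z^{(d)}$ from $z$ by redrawing all coordinates in the subtree rooted at $v_d(z)$, including its root. The event that $v_d(z)$ is a given node depends only on the bits at the proper ancestors of that node. Hence $z^{(d)}$ is uniform as well.

The next lemma says that an event can be much more likely when the walk visits a given deep node only if it depends on the earlier part of the walk.

**Lemma 6.** *For every Boolean function $\varphi$ on $\{0,1\}^V$ and every node $w$ of depth $d$,*
$$
\Pr[\varphi(z)=1\text{ and }v_d(z)=w]\le2^{-d}\Pr[\varphi(z)=1]+\sum_{j<d}2^{j+1-d}\Pr[\varphi(z)\ne\varphi(z^{(j)})].
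$$

*Proof.* Let $w_0,\dots,w_d=w$ be the path from the root to $w$. Let $E_j$ be the event $v_j(z)=w_j$. It fixes exactly the bits at $w_0,\dots,w_{j-1}$, and has probability $2^{-j}$. Put $\pi_j=\Pr[\varphi(z)=1\mid E_j]$.

The distribution of $z^{(j)}$ given $E_{j+1}$ equals that of $z$ given $E_j$. Hence
$$
\pi_{j+1}-\pi_j=\mathbb E\bigl[\varphi(z)-\varphi(z^{(j)})\mid E_{j+1}\bigr]\le2^{j+1}\Pr[\varphi(z)\ne\varphi(z^{(j)})].
$$
Sum over $j<d$, and note that the probability to be bounded is $2^{-d}\pi_d$. ∎

We measure how far the difference between the runs has travelled by
$$
e_t(d)=\mathbb E\,\bigl|Z_t(z)\triangle Z_t(z^{(d)})\bigr|.
$$

**Lemma 7.** *For all $0\le t\le T$ and $0\le d\le h$, we have $e_t(d)\le18h\cdot87^t\,2^{-d/2}$.*

*Proof.* We use induction on $t$, starting from $e_0(d)=0$. Assume the claim for some $t<T$, and put $M=18h\cdot87^t$. By (6), $|Z_t(z)|\le M$ for all $z$.

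Fix $d$. Let $K$ count the elements of $Z_t(z)$ whose neighbours in $B_t(z)$ and in $B_t(z^{(d)})$ differ. Lemma 2 and (6) give
$$
e_{t+1}(d)\le3e_t(d)+6\,\mathbb E K.\tag{7}
$$

The outcomes in which $z$ or $z^{(d)}$ lies outside $G$ contribute at most $2\cdot2^{-h}M$ to $\mathbb EK$.

Suppose both lie in $G$. By Lemma 5(a), an element $\omega$ is counted in $K$ only if $N_t(\omega)$ meets the subtree of $v_d(z)$. Then $v_d(z)$ is one of at most two nodes of depth $d$, and these nodes do not depend on $z$. Apply Lemma 6 to each of them, with $\varphi$ the indicator of $\omega\in Z_t(z)$, and sum over $\omega\in\Omega_t$. We obtain
$$
\mathbb EK\le2\cdot2^{-h}M+2\cdot2^{-d}M+4\sum_{j<d}2^{j-d}e_t(j).
$$

By the induction hypothesis, the last sum is at most $M2^{-d/2}\sum_{i\ge1}2^{-i/2}\le\frac52M2^{-d/2}$. Hence $\mathbb EK\le14M2^{-d/2}$. Substituting in (7) gives $e_{t+1}(d)\le87M2^{-d/2}$. ∎

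### 6.3. The separation theorem

**Theorem 3.** *A sorting process with $T$ rounds agrees with $\mathrm{IW}_h$ on at most a fraction*
$$
\tfrac12+41h\cdot87^T\,2^{-h/2}
$$
*of all inputs.*

*Proof.* Fix a simple setting, and let $\operatorname{out}(z)$ be the output of the actual run. Then
$$
\operatorname{out}(z)\equiv|B_T(z)\cap O|+|Z_T(z)\cap O|\pmod2.
$$

The strings $z$ and $z^{(h)}$ can differ only at the leaf $v_h(z)$. By Lemma 5(b), the first summand is the same for both, unless one of them lies outside $G$ or $v_h(z)$ is one particular node. These exceptions have probability at most $3\cdot2^{-h}$. The second summand changes with probability at most $e_T(h)$. Thus
$$
\Pr[\operatorname{out}(z)\ne\operatorname{out}(z^{(h)})]\le3\cdot2^{-h}+18h\cdot87^T2^{-h/2}.
$$

The correct answer on $z$ is the leaf bit that was discarded in forming $z^{(h)}$. It is uniform and independent of $z^{(h)}$. So $\operatorname{out}(z^{(h)})$ equals it with probability exactly $1/2$, and $\operatorname{out}(z)$ equals it with probability at most
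$$
\tfrac12+3\cdot2^{-h}+18h\cdot87^T2^{-h/2}.
$$
By Lemma 4, the settings that are not simple add at most $20\cdot27^T2^{-h}$. The stated bound follows. ∎

We can now answer the question of the introduction.

**Theorem 4.** *The total Boolean function $\mathrm{IW}_h$ is computable in $O(\log\log n)$ steps on a CREW PRAM with $o(n)$ processors. Every EREW or ERCW PRAM that computes it needs $\Omega(\log n)$ steps, even if it is randomized and may err with probability $1/3$.*

*Proof.* The upper bound is Theorem 2. For the lower bound, note that $87^2<2^{13}$. By Theorems 1 and 3, a deterministic ERCW PRAM with $\tau$ steps is correct on at most a fraction
$$
\tfrac12+41h\cdot2^{13\tau-h/2}
$$
of the inputs. By averaging, the same bound holds for the success probability of a randomized machine on a random input. Success probability $2/3$ therefore requires $\tau\ge h/26-O(\log h)$. ∎

By Fact 1 and the general $O(\log n)$ upper bound, this gap is optimal. Together with the lower bound for OR [3], the theorem also shows that ERCW and CREW PRAMs are incomparable on total Boolean functions.

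**Corollary 1.** *For every $\kappa=\kappa(n)\ge2$, the time needed to compute $\mathrm{IW}_h$ on a CREW PRAM with contention $\kappa$ is*
$$
\Theta\!\left(\frac{\log n}{\log\kappa}+\log\log n\right).
$$

*Proof.* The upper bound is Theorem 2. Theorems 1 and 3 give the lower bound $\Omega(\log n/\log\kappa)$. The function depends on every table bit, since for $a=\mathbf 0$ it returns the bit at address $b$. So Fact 1 gives the lower bound $\Omega(\log\log n)$. ∎

Finally, consider the problem studied in [6]. An instance of *Boolean decision tree evaluation* consists of the values of $2^\mu$ Boolean variables and a complete binary tree of height $\ell$. Each node carries the $\mu$-bit name of a variable. The variables steer a walk from the root, and the output is the value of the variable at the leaf reached.

**Corollary 2.** *Boolean decision tree evaluation requires $\Omega(\min(\mu,\ell))$ steps on a randomized ERCW PRAM with error at most $1/3$. For $\mu=\ell$, its EREW time is $\Theta(\log N)$, where $N$ is the input length.*

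*Proof.* We may assume that $h=\lfloor\min(\mu,\ell)/10\rfloor$ is at least $3$. The function $\mathrm{IW}_h$ has at most $2^\mu$ variables. It is computed by a tree of height $10h$ that first reads the key and then follows the walk. Extend this tree to height $\ell$ by adding levels at the top, each of whose nodes has two identical subtrees.

Fixing this tree in the input turns any machine for tree evaluation into a machine for $\mathrm{IW}_h$, so Theorem 4 applies. For $\mu=\ell$ we have $\log N=\Theta(\ell)$, and the general upper bound matches. ∎

## 7. Discussion

A query of index logic has polylogarithmic decision tree depth, and hence CREW time $O(\log\log n)$ when the number of processors is unrestricted [12]. Theorem 4 shows that, under exclusive reading, such a query can be as hard as any Boolean function. It would be interesting to find a fragment of index logic that corresponds to EREW time $O(\log\log n)$.

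More generally, EREW time is not determined by decision tree depth, or by any polynomially related measure. Indeed, parity on $h$ bits and $\mathrm{IW}_h$ both have depth $\Theta(h)$, while their EREW times are $\Theta(\log h)$ and $\Theta(h)$. We do not know a combinatorial measure that characterizes EREW time.

Lastly, owner writing and exclusive writing are equally powerful for total Boolean functions when reading is concurrent [12]. Our proof does not decide whether the same holds when reading is exclusive.
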